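\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\m}{\mathfrak m}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\GHP}{d_{\mathrm{GHP}}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diam}{diam}

\title{Almost Lipschitz stability of Laplace spectra with Ricci curvature bounds and in collapsed limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

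\begin{abstract}
By a theorem of Cheeger and Colding, Laplace eigenvalues are continuous under measured Gromov--Hausdorff convergence with a lower Ricci curvature bound. This paper determines the optimal exponent of continuity. On compact $\RCD(-K,N)$ spaces of bounded diameter, collapsed or not, each eigenvalue is H\"older continuous of every order less than one in the Gromov--Hausdorff--Prokhorov distance. When the measures are close in the $\infty$-Wasserstein distance, the numbers $(1+\lambda_k)^{-1/2}$ are Lipschitz up to a power of a logarithm, uniformly in $k$. Corresponding bounds hold for heat flows and eigenfunctions. As a consequence, a large random sample with inexact distances determines the spectrum with an error that is linear in the noise, up to logarithms.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection*{Background}
Fukaya \cite{Fuk} proved that Laplace eigenvalues are continuous in the measured Gromov--Hausdorff topology on manifolds with bounded sectional curvature and diameter. He conjectured that a lower Ricci curvature bound is enough, and Cheeger--Colding \cite{CC} confirmed this. Ding \cite{Ding} obtained the convergence of heat kernels, and Gigli--Mondino--Savar\'e \cite{GMS} extended the theory to $\RCD$ spaces. These proofs use compactness and do not give a rate.

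A rate is needed in data analysis, where a space is known only through finitely many points and their approximate distances. For graph Laplacians on such points, error bounds are available under bounded geometry \cite{BIK1,GGHS,Aino}, and convergence is known under bounds on the Ricci curvature and the injectivity radius \cite{BM}. Inagaki \cite{Ina} dispensed with the injectivity radius and treated non-collapsed Ricci limit spaces. His bounds contain integrals of volume and distance distortion, and they reach the limit spaces through the qualitative theorem of Cheeger--Colding.

Behind these results is a question that does not depend on the algorithm: \emph{if a space with a lower Ricci curvature bound is known up to an error $\delta$, how accurately is its spectrum determined?}

The closest earlier work is that of Burago--Ivanov--Kurylev \cite{BIK2}. They proved spectral stability for averaging operators at a fixed scale $h$; see \cite{Div} for empirical versions. A perturbation of size $\delta$ changes such an operator by about $\delta/h$, and even on a flat torus its eigenvalues differ from the Laplace eigenvalues by about $h^2$. This approach therefore stops at $\delta^{2/3}$. The same exponent follows, under two-sided sectional curvature bounds and an injectivity radius bound, from the bi-Lipschitz estimate in \cite{FIKLN}. We know of no published rate under a lower Ricci curvature bound alone.

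We show that the correct exponent is $1$. No lower volume bound is needed, and the two spaces may have different dimensions.

\subsection*{Main theorems}
Fix $K\ge0$ and $N,D\ge2$. Let $\M=\M(K,N,D)$ be the class of compact $\RCD(-K,N)$ spaces $(X,d,\m_X)$ such that $\m_X$ is a probability measure of full support and $D^{-1}\le\diam X\le D$. It contains the closed manifolds of dimension at most $N$ with $\mathrm{Ric}\ge-K$ and such a diameter, with normalized volume, and all their measured Gromov--Hausdorff limits. For suitable $K$ and $D$ and for $N=m+1$, it contains the $m$-dimensional weighted manifolds of \cite{Ina} and their limits. Let
\[
0=\lambda_0(X)<\lambda_1(X)\le\lambda_2(X)\le\cdots
\]
be the eigenvalues of $-\Delta$, and let $p^X_t$ be the heat kernel.

\begin{definition}\label{def:close}
Two spaces $X,Y\in\M$ are \emph{$(\delta,\theta)$-close} if they are isometrically embedded in a metric space $Z=X\cup Y$, their Hausdorff distance is at most $\delta$, and there is a coupling $\pi$ of $\m_X$ and $\m_Y$ with $\pi\{(x,y):d(x,y)>\delta\}\le\theta$.
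\end{definition}

The infimum of the $\delta$ for which $X$ and $Y$ can be made $(\delta,\delta)$-close is the Gromov--Hausdorff--Prokhorov distance $\GHP(X,Y)$. It metrizes measured Gromov--Hausdorff convergence on $\M$ \cite{Mie}. Using $(\delta,0)$-closeness instead gives a distance $d_\infty$, based on the $\infty$-Wasserstein distance that is customary for graph Laplacians \cite{BIK2,GGHS}. It defines the same topology, since $\GHP\le d_\infty\le C\GHP^{1/N}$ by Lemma~\ref{lem:upgrade}.

In what follows, $0<\delta\le e^{-10}$ and $L=\log(1/\delta)$. Constants $C,c,C_0,C_1,\dots$ depend only on $K,N,D$, and $C_k$ in statements about the $k$-th eigenvalue may also depend on $k$.

\begin{theorem}\label{thm:GHP}
If $X,Y\in\M$ are $(\delta,\delta)$-close, then
\[
|\lambda_k(X)-\lambda_k(Y)|\le C_k\,\delta\exp\bigl(C\sqrt{L\log L}\bigr).
\]
In particular, $\lambda_k$ is H\"older continuous on $(\M,\GHP)$ with every exponent less than $1$.
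\end{theorem}

For the distance $d_\infty$ the loss is a power of $L$, and the bound is uniform over the whole spectrum.

\begin{theorem}\label{thm:infty}
If $X,Y\in\M$ are $(\delta,0)$-close, then
\[
\sup_{k\ge0}\left|\frac1{\sqrt{1+\lambda_k(X)}}-\frac1{\sqrt{1+\lambda_k(Y)}}\right|\le C\delta L^{5N+9}.
\]
Moreover, for all $t>0$ and all $x\in X$, $y\in Y$ with $d(x,y)\le\delta$,
\[
W_1\bigl(p^X_t(x,\cdot)\m_X,\;p^Y_t(y,\cdot)\m_Y\bigr)\le C\delta L^{5N+9}.
\]
\end{theorem}

The power of $\delta$ cannot be raised in either theorem. The circles of diameters $1$ and $1+\delta$ can be made $(\delta,0)$-close, and their first eigenvalues are $\pi^2$ and $\pi^2(1+\delta)^{-2}$.

Eigenfunctions obey the same bounds.

\begin{theorem}\label{thm:EF}
Let $X,Y\in\M$ be $(\delta,\theta)$-close, let $f$ be an $L^2$-normalized eigenfunction of $X$ with eigenvalue $\lambda_k(X)$, and let $0<\gamma\le1$. There is a linear combination $g$ of eigenfunctions of $Y$ with eigenvalues in $[\lambda_k(X)-\gamma,\lambda_k(X)+\gamma]$ such that
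\begin{align*}
\int|f(x)-g(y)|\,d\pi&\le C_k\gamma^{-1}\delta\exp\bigl(C\sqrt{L\log L}\bigr)&&\text{if }\theta=\delta,\\
\sup_{d(x,y)\le\delta}|f(x)-g(y)|&\le C_k\gamma^{-1}\delta L^{5N+9}&&\text{if }\theta=0.
\end{align*}
\end{theorem}

We now return to data. Let $x_1,\dots,x_n$ be independent points with law $\m_X$, where $n\ge2$. Suppose that we observe only numbers $\tilde d_{ij}$ with $|\tilde d_{ij}-d(x_i,x_j)|\le\eta$. These errors need not be random. Define the misfit of $Y\in\M$ by
\[
\operatorname{mis}(Y)=\inf_{y_1,\dots,y_n\in Y}\Bigl\{\max_{i,j}|d(y_i,y_j)-\tilde d_{ij}|+W_\infty\Bigl(\tfrac1n\textstyle\sum_i\delta_{y_i},\m_Y\Bigr)\Bigr\}.
\]

\begin{theorem}\label{thm:data}
Let $X\in\M$ and $q\ge1$. With probability at least $1-n^{-q}$, every $\hat X\in\M$ with $\operatorname{mis}(\hat X)\le\inf_{\M}\operatorname{mis}+1/n$ satisfies
\[
\sup_{k\ge0}\Bigl|(1+\lambda_k(\hat X))^{-1/2}-(1+\lambda_k(X))^{-1/2}\Bigr|\le C(K,N,D,q)\,\bigl(\eta+n^{-1/N}\bigr)(\log n)^{5N+11}.
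\]
\end{theorem}

For $\eta\le1$, the circles of diameters $1$ and $1+\eta$ can produce the same data. Hence no procedure has a worst-case error smaller than $c\eta$. For uniform samples on an $m$-manifold the sampling term is $n^{-1/m}$, whereas the leading term in \cite{Ina} is $(\log n/n)^{m/(m+2)^2}$. The two statements differ in kind, however. Theorem~\ref{thm:data} concerns the information contained in intrinsic distances, and it does not provide an efficient algorithm. We do not claim that its dependence on $n$ is optimal. We also do not know whether the factors involving $L$ can be removed from the eigenvalue bounds.

\subsection*{Strategy of the proof}
The proof has three ingredients.
\begin{enumerate}[label=\textbf{\roman*)}]
\item \textbf{Transfer of energy by the Hopf--Lax semigroup.}
The average over $0<s<\tau$ of the Dirichlet energy of $Q_sF$ equals $\frac2\tau\int(F-Q_\tau F)$. This expression involves no derivatives, so it changes by $O(\delta/\tau)$ when $X$ is replaced with $Y$. The price is the correction $w=Q_sF-F$. The curvature bound makes $\Delta w$ a measure of total mass $O(\tau)$. These facts about $Q_s$ come from \cite{AGS1,Kuw,MS}.
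\item \textbf{Absorption of the correction.}
Discarding $w$ would cost its energy $O(\tau^2)$ and lead to $\delta^{2/3}$ again. Instead we reproduce $w$ on $Y$ as the potential of the measure $\Delta w$. The remaining error is the difference of the two Green functions, tested on a measure of mass $O(\tau)$. It is thus a small multiple of the quantity we wish to bound. Working at all locations and scales at once, we can absorb it while $1/\tau$ is only a power of $L$.
\item \textbf{A weight for the unmatched mass.}
When $\theta>0$, the mass on which the coupling fails may be concentrated. We measure all errors against a Riesz-type potential of this mass, whose order is slightly larger than one. With this choice, testing against $\Delta w$ still gains a power of $\tau$.
\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:pre} recalls the analysis on $\RCD$ spaces and introduces the weight. Section~\ref{sec:kernel} defines the discrepancy $\Omega$ of the two heat flows and bounds the difference of the heat kernels in terms of it. Sections~\ref{sec:HL} and~\ref{sec:Duh} bound the resolvents by the heat flows and the heat flows by the resolvents, which yields a bound for $\Omega$. Section~\ref{sec:final} proves the main theorems. Appendix~\ref{app} contains the transport estimates for data sets.

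\section{Preliminaries}\label{sec:pre}

We write $\lip f$ for the local slope, $\Lip f$ for the Lipschitz constant, and $\bar t=\min\{t,1\}$. Lipschitz functions are extended by McShane's lemma, keeping the Lipschitz constant and the range.

\subsection{Heat flow and resolvents}
Let $X\in\M$, $\E(u,v)=\int\langle\nabla u,\nabla v\rangle\,d\m_X$, $\E(u)=\E(u,u)$, and $P_t=e^{t\Delta}$. We use the following known facts.

The space $X$ is geodesic, and by the Bishop--Gromov inequality \cite{Stu},
\begin{equation}\label{eq:doub}
\m_X(B(x,a'))\le C(a'/a)^N\m_X(B(x,a))\qquad(0<a\le a').
\end{equation}
Testing with tent functions on disjoint balls gives $\lambda_k(X)\le C_k$. For $0<a\le1$ there is a Lipschitz cutoff $0\le\chi\le1$, equal to $1$ on $B(x,a)$ and supported in $B(x,2a)$, with $a|\nabla\chi|+a^2|\Delta\chi|\le C$ \cite[Lemma~3.1]{MN}.

The heat kernel satisfies $p_1\ge c$ and, for all $t>0$,
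\begin{equation}\label{eq:gauss}
\bigl(p_t+\bar t^{1/2}\lip p_t+\bar t\,|\Delta p_t|+\bar t^{3/2}\lip\Delta p_t\bigr)(x,x')\le\frac{C\,e^{-d(x,x')^2/(Ct)}}{\m_X(B(x,\sqrt t))}.
\end{equation}
The derivatives may be taken in either variable. See \cite{JLZ} for the first two terms and \cite{Dav} for the third. The fourth term and the range $t\ge1$ follow by the semigroup property. Finally, by \cite{AGS2},
\begin{equation}\label{eq:W2}
W_2\bigl(p_t(x,\cdot)\m_X,\,p_t(x',\cdot)\m_X\bigr)\le e^{Kt}d(x,x').
\end{equation}

Since $p_1\ge c$, the oscillation of $P_tf$ decays exponentially. With \eqref{eq:gauss}, this gives
\begin{equation}\label{eq:lip}
\|P_tf-f\|_\infty\le C\sqrt t\,\Lip f,\qquad \Lip P_tf+\bar t\,\Lip\Delta P_tf\le Ce^{-ct}\Lip f.
\end{equation}

For $0<r\le1$ put
\[
R_r=(r^{-2}-\Delta)^{-1}=\int_0^\infty e^{-t/r^2}P_t\,dt,\qquad \E_r(u,v)=\E(u,v)+r^{-2}\int uv\,d\m_X.
\]
Then $\|R_r\phi\|_\infty\le r^2\|\phi\|_\infty$ and $\Lip R_r\phi\le Cr^2\Lip\phi$. If $\phi$ vanishes outside a set $E$, then \eqref{eq:gauss} and the inequality $\frac t{2r^2}+\frac{a^2}{Ct}\ge\frac a{C_0r}$ give
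\begin{equation}\label{eq:offdiag}
|R_r\phi|+r\lip R_r\phi\le Cr^2\|\phi\|_\infty\,e^{-d(\cdot,E)/(C_0r)}.
\end{equation}
For $\phi\in L^2$ and Lipschitz $v$, expanding $\E_r(v-R_r\phi)\ge0$ gives
\begin{equation}\label{eq:var}
\int\phi R_r\phi\,d\m_X\ge2\int\phi v\,d\m_X-\E_r(v).
\end{equation}

\subsection{The Hopf--Lax semigroup}
For Lipschitz $F$ and $s>0$, let
\[
Q_sF(x)=\min_{x'\in X}\Bigl\{F(x')+\frac{d(x,x')^2}{2s}\Bigr\},\qquad Q_0F=F.
\]
By \cite[Section~3]{AGS1}, the slope $\lip Q_sF(x)$ is at most $\max d(x,x_s)/s$, where $x_s$ ranges over the minimizers, and $\partial_s^+Q_sF=-\frac12(\lip Q_sF)^2$. The slope of a Lipschitz function agrees almost everywhere with the norm of its gradient \cite{Che}. Hence
\begin{equation}\label{eq:HJ}
\int_X(F-Q_sF)\,d\m_X=\frac12\int_0^s\E(Q_{s'}F)\,ds'.
\end{equation}

\subsection{An error-controlling weight on two close spaces}
From now until the end of Section~\ref{sec:Duh}, let $X,Y\in\M$ be $(\delta,\theta)$-close and fix $0<\epsilon\le1/2$. No constant depends on $\epsilon$.

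A pair $(x,y)\in X\times Y$ \emph{represents} $z\in Z$ if both points lie within distance $\delta$ of $z$. Fix a Borel map $X\ni x\mapsto y_x\in Y$ with $d(x,y_x)\le\delta$. Balls are now taken in $Z$, and
\[
\m=\m_X+\m_Y,\qquad V(z,a)=\m(B(z,a)).
\]
By \eqref{eq:doub}, $V(z,a')\le C(a'/a)^NV(z,a)$ for $2\delta\le a\le a'$. Thus for $a\ge4\delta$ we can cover $Z$ by balls of radius $a$ with bounded overlap, and we can estimate integrals of exponentially decaying functions by summing over dyadic annuli.

Let $\beta$ be the sum of the two marginals of the restriction of $\pi$ to $\{d>\delta\}$. Its mass is at most $2\theta$. Let $\mathcal A=\{4\delta,8\delta,16\delta,\dots,a_*\}$, where $a_*$ is the first term larger than $D+1$, so that $B(z,a_*)=Z$.

\begin{definition}
For a constant $C_1\ge4$, fixed in the next proof, set
\[
\kappa_b(z)=\frac{\beta(B(z,b))}{V(z,b)},\qquad \zeta(z)=C_1\Bigl(\delta+\sum_{b\in\mathcal A}(b/\delta)^\epsilon\,b\,\kappa_b(z)\Bigr).
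\]
\end{definition}
If $\theta=0$, then $\zeta$ is the constant $C_1\delta$.

\begin{lemma}\label{lem:weight}
Let $B=B(z,a)$ with $a\ge4\delta$.
\begin{enumerate}
\item Both $\min\{a,1\}\,\beta(B)$ and $\int_B\zeta\,d\m$ are at most $CV(z,a)\inf_B\zeta$.
\item If $a\ge\zeta(z)$ and $(x,y)$ represents $z$, then $V(z,a)\le C\min\{\m_X(B(x,a)),\m_Y(B(y,a))\}$.
\item Let $a\le1$ and $0<\tau<1$. Suppose that a measure $\sigma\ge0$ satisfies
\[
\sigma(B(z',b))\le\min\{b^{-1},\tau ab^{-2}\}\,V(z',b)\qquad(z'\in B(z,2a),\ 4\delta\le b\le a).
\]
Then $\int_B\zeta\,d\sigma\le C\epsilon^{-1}\tau^\epsilon a^{-1}V(z,a)\inf_B\zeta$.
\item $\int_Z\zeta\,d\m\le C(\delta+\theta\delta^{-\epsilon})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $a\le a_*$. Fix $z_0\in B$. For $a\le b\le a_*$, let $b'$ be the least element of $\mathcal A$ that is at least $4b$, or $a_*$ if there is none. Doubling gives $\kappa_b(z')\le C\kappa_{b'}(z_0)$ for $z'\in B$, and also $\beta(B(z,2a))\le CV(z,a)\kappa_{a'}(z_0)$. Hence
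\begin{equation}\label{eq:beta}
(a/\delta)^\epsilon a\,\beta(B(z,2a))\le CC_1^{-1}V(z,a)\zeta(z_0),
\end{equation}
with $C$ independent of $C_1$. This proves the first bound in (i).

Choose $C_1$ so large that \eqref{eq:beta} gives $\beta(B)\le V(z,a)/2$ whenever $a\ge\zeta(z)$. The coupling gives $\m_Y(B)\le\m_X(B(z,a+\delta))+\beta(B)$. Thus $V(z,a)\le4\m_X(B(z,a+\delta))$, and (ii) follows from \eqref{eq:doub} and symmetry.

Next suppose that $\sigma(B(z',b))\le M(b)V(z',b)$ for $z'$ and $b$ as in (iii). For $b<a$, Fubini's theorem and doubling give
\[
\int_B\kappa_b\,d\sigma\le CM(b)\,\beta(B(z,2a)).
\]
On $B$, the term $\delta$ and the terms with $b\ge a$ in the definition of $\zeta$ add up to at most $C\zeta(z_0)$. With \eqref{eq:beta}, we obtain
\[
\int_B\zeta\,d\sigma\le CV(z,a)\zeta(z_0)\Bigl(M(a)+\sum_{b\in\mathcal A,\,b<a}(b/a)^{1+\epsilon}M(b)\Bigr).
\]
The choice $\sigma=\m$, $M=1$ completes (i). For $M(b)=\min\{b^{-1},\tau ab^{-2}\}$, splitting the sum at $b=\tau a$ bounds the bracket by $C\epsilon^{-1}\tau^\epsilon/a$. This proves (iii). Finally, $\int\kappa_b\,d\m\le C\theta$ by Fubini's theorem, which gives (iv).
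\end{proof}

\section{Pointwise bounds for the difference of the heat kernels}\label{sec:kernel}

We now introduce the quantity that the rest of the paper estimates.

\begin{definition}
Let $\Omega$ be the least number $\ge1$ such that
\begin{equation}\label{eq:Omega}
|P^X_tf(x)-P^Y_tf(y)|\le\Omega\,\zeta(z)\Lip f
\end{equation}
for all $t>0$, all Lipschitz $f\colon Z\to\mathbb R$, all $z\in Z$, and all $(x,y)$ representing $z$.
\end{definition}
The left side is at most $\diam Z\cdot\Lip f$ and $\zeta\ge\delta$, so $\Omega$ is finite.

For $\ell\ge4\delta$ put $\Gamma_\ell(z,z')=e^{-d(z,z')/\ell}/V(z,\ell)$. If a measure $\sigma\ge0$ satisfies $\sigma(B(\cdot,\ell))\le MV(\cdot,\ell)$, then by doubling
\begin{equation}\label{eq:schur}
\sup_z\int\Gamma_\ell(z,z')\,d\sigma(z')+\sup_{z'}\int\Gamma_\ell(z,z')\,d\sigma(z)\le CM.
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $(x,y)$ represent $z$, let $(x',y')$ represent $z'$, and let $\sqrt t\ge\max\{\zeta(z),\zeta(z')\}$. Then, with $\ell=C_2\sqrt{Lt}$,
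\[
|p^X_t(x,x')-p^Y_t(y,y')|\le CL^{N/2}\,\Omega\,\frac{\zeta(z)+\zeta(z')}{\bar t^{1/2}}\,\Gamma_\ell(z,z').
\]
\end{lemma}

\begin{proof}
Extend $g=p^X_{t/2}(x',\cdot)$ and $g'=p^Y_{t/2}(y,\cdot)$ to $Z$. By \eqref{eq:gauss} and Lemma~\ref{lem:weight}(ii),
\[
\|g\|_\infty+\bar t^{1/2}\Lip g\le\frac C{V(z',\sqrt t)},\qquad\|g'\|_\infty+\bar t^{1/2}\Lip g'\le\frac C{V(z,\sqrt t)}.
\]
We have $p_t^X(x,x')=P^X_{t/2}g(x)$ and $p_t^Y(y,y')=P^Y_{t/2}g'(y')$. Thus \eqref{eq:Omega} gives
\[
\Bigl|p_t^X(x,x')-\int gg'\,d\m_Y\Bigr|\le\Omega\zeta(z)\Lip g,\qquad
\Bigl|p_t^Y(y,y')-\int gg'\,d\m_X\Bigr|\le\Omega\zeta(z')\Lip g'.
\]
Compare the two integrals by means of $\pi$. Since $\int g\,d\m_X=\int g'\,d\m_Y=1$, the set $\{d\le\delta\}$ contributes at most $\delta(\Lip g+\Lip g')$. Its complement contributes at most
\[
\|g'\|_\infty\int_Xg\,d\beta+\|g\|_\infty\int_Yg'\,d\beta\le C\bar t^{-1/2}\bigl(\|g'\|_\infty\zeta(z')+\|g\|_\infty\zeta(z)\bigr),
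\]
by \eqref{eq:gauss} and Lemma~\ref{lem:weight}(i). Therefore
\[
|p^X_t(x,x')-p^Y_t(y,y')|\le\frac{C\Omega}{\bar t^{1/2}}\Bigl(\frac{\zeta(z)}{V(z',\sqrt t)}+\frac{\zeta(z')}{V(z,\sqrt t)}\Bigr).
\]
If $d(z,z')\le\ell$, both volumes are at least $cL^{-N/2}V(z,\ell)$, and the lemma follows. If $d(z,z')>\ell$ and $C_2$ is large, then \eqref{eq:gauss} bounds each of the two kernels by $C\delta e^{-d(z,z')/\ell}/V(z,\sqrt t)\le CL^{N/2}\delta\,\Gamma_\ell(z,z')$.
\end{proof}

\section{Hopf--Lax transfer: Bounds for the resolvents in terms of the heat flows}\label{sec:HL}

Fix $r\in[4\delta,1]$, $\tau\in(0,1)$, and a ball $E\subset Z$. Put
\[
\varrho=e^{-d(\cdot,E)/(C_0r)},\qquad I=\int_Z\zeta\varrho\,d\m.
\]
The function $\varrho$ varies by a bounded factor on balls of radius $Cr$. We call $\phi\colon Z\to\mathbb R$ \emph{admissible} if it vanishes outside $E$, $|\phi|\le r^{-1}$, and $\Lip\phi\le r^{-2}$. This section estimates the symmetric bilinear form
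\[
\D_r(\phi,\psi)=\int_Y\psi R_r^Y\phi\,d\m_Y-\int_X\psi R_r^X\phi\,d\m_X.
\]

Covering $Z$ by balls of radius $r$, Lemma~\ref{lem:weight}(i) gives $r\int\varrho\,d\beta\le CI$. Consequently, if $g$ on $X$ and $g'$ on $Y$ satisfy $|g|,|g'|\le Mr\varrho$, and $|g(x)-g'(y)|\le M\delta\varrho(x)$ whenever $d(x,y)\le\delta$, then
\begin{equation}\label{eq:transfer}
\Bigl|\int g\,d\m_X-\int g'\,d\m_Y\Bigr|\le M\delta\int\varrho\,d\m+Mr\int\varrho\,d\beta\le CMI.
\end{equation}

Part (ii) of the next lemma is a localized form of the propagation of Laplacian bounds by the Hopf--Lax semigroup, due to Mondino--Semola \cite{MS} and based on Kuwada's duality \cite{Kuw}.

\begin{lemma}\label{lem:HL}
Let $\phi$ be admissible. The function $F=R_r^X\phi$ has an extension to $Z$ such that $v_s=Q_s^XF$ and $\tilde v_s=Q_s^YF$ have the following properties for $0\le s\le\tau r$.
\begin{enumerate}
\item Both functions are $C$-Lipschitz and are bounded in absolute value by $Cr\varrho$. If $d(x,y)\le\delta$, then $|v_s(x)-\tilde v_s(y)|\le C\delta\varrho(x)$.
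\item There is a signed measure $\nu_s$ on $X$ with $\E_r(v_s-F,u)=\int u\,d\nu_s$ for all Lipschitz $u$, and
\[
|\nu_s|(B(x,a))\le C\varrho(x)\min\{a^{-1},\tau ra^{-2}\}\,\m_X(B(x,a))\qquad(x\in X,\ 0<a\le r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:offdiag}, $F/\varrho$ is bounded by $Cr$ and has slope at most $C$. Since $X$ is geodesic, it is $C$-Lipschitz. Extend it to $Z$ and multiply by $\varrho$. This gives an extension with
\[
|F|\le Cr\varrho,\qquad|F(z)-F(z')|\le C\max\{\varrho(z),\varrho(z')\}\,d(z,z').
\]
Let $s>0$, and let $x_s$ be a minimizer for $v_s(x)$. From $d(x,x_s)^2/(2s)\le F(x)-F(x_s)$ we first get $d(x,x_s)\le Cr$, and then
\begin{equation}\label{eq:min}
d(x,x_s)\le Cs\varrho(x),\qquad0\le F-v_s\le Cs\varrho,\qquad\lip v_s\le C\varrho.
\end{equation}
The same holds on $Y$.

Let $d(x,y)\le\delta$, and choose $y'\in Y$ within $\delta$ of $x_s$. Then $d(y,y')\le d(x,x_s)+2\delta$. A geodesic of $Y$ from $y$ to $y'$ therefore contains a point $y''$ with $d(y,y'')\le d(x,x_s)$ and $d(y'',x_s)\le3\delta$. Hence
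\[
\tilde v_s(y)\le F(y'')+\frac{d(x,x_s)^2}{2s}\le v_s(x)+C\delta\varrho(x).
\]
The reverse inequality is proved in the same way, and (i) follows.

For (ii), integrate $v_s(x')\le F(x'')+d(x',x'')^2/(2s)$ against an optimal coupling of the heat kernel measures centered at $x$ and $x_s$. By \eqref{eq:W2},
\[
\frac{P_tv_s(x)-v_s(x)}t\le\frac{P_tF(x_s)-F(x_s)}t+\frac{e^{2Kt}-1}{2t}\,\frac{d(x,x_s)^2}s.
\]
The function $\Delta F=r^{-2}F-\phi$ is $Cr^{-2}$-Lipschitz. By \eqref{eq:min}, the right side is at most $\Delta F(x)+C'sr^{-2}\varrho(x)+o(1)$ as $t\to0$, uniformly in $x$. Put $w=v_s-F$ and test with Lipschitz functions $u\ge0$. We find that
\[
u\mapsto\E(w,u)+C'sr^{-2}\int u\varrho\,d\m_X
\]
is a nonnegative functional, so it is represented by a measure $\nu^+\ge0$. Set
\[
\nu_s=\nu^++r^{-2}(w-C's\varrho)\,\m_X.
\]
Let $\chi$ be the cutoff for $B(x,a)$ from Section~\ref{sec:pre}. Using either $|\nabla w|\le C\varrho$, or $|w|\le Cs\varrho$ and the bound on $\Delta\chi$, we get
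\[
|\E(w,\chi)|\le C\varrho(x)\min\{a^{-1},sa^{-2}\}\,\m_X(B(x,a)).
\]
The remaining terms have density at most $Csr^{-2}\varrho$, and $sr^{-2}\le\min\{a^{-1},sa^{-2}\}$. This proves (ii).
\end{proof}

By covering, Lemma~\ref{lem:HL}(ii) and Lemma~\ref{lem:weight}(iii) imply
\begin{gather}
|\nu_s|(B(x,a))\le\frac{C\,\m_X(B(x,a))}{\min\{a,r\}}\qquad(x\in X,\ a>0),\label{eq:frost}\\
\int\zeta\,d|\nu_s|\le C\epsilon^{-1}\tau^\epsilon\,\frac Ir.\label{eq:trace}
\end{gather}
The small factor $\tau^\epsilon$ in \eqref{eq:trace} is what will allow us to absorb $\Omega$. Set
\[
\Theta=\tau^{-1}+\epsilon^{-1}\tau^\epsilon L^{N/2+1}\Omega.
\]

\begin{proposition}\label{prop:res}
Every admissible $\phi$ satisfies $|\D_r(\phi,\phi)|\le C\Theta I/r$.
\end{proposition}

\begin{proof}
The hypotheses and the constant $\Omega$ are symmetric in $X$ and $Y$. It therefore suffices to prove $\D_r(\phi,\phi)\ge-C\Theta I/r$.

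We first choose the time $s$. By \eqref{eq:HJ} on both spaces, Lemma~\ref{lem:HL}(i), and \eqref{eq:transfer},
\[
\int_0^{\tau r}\bigl(\E^Y(\tilde v_s)-\E^X(v_s)\bigr)\,ds\le CI.
\]
Fix $s\in(0,\tau r)$ at which the integrand is at most $CI/(\tau r)$. Write $v=v_s$, $\tilde v=\tilde v_s$, $\nu=\nu_s$, $w=v-F$, and $J=\int\zeta\,d|\nu|$. Applying \eqref{eq:transfer} to the squares of $v$ and $\tilde v$, and to their products with $\phi$, we obtain
\begin{equation}\label{eq:energy}
\E_r^Y(\tilde v)\le\E_r^X(v)+\frac{CI}{\tau r},\qquad\Bigl|\int\phi\tilde v\,d\m_Y-\int\phi v\,d\m_X\Bigr|\le\frac{CI}r.
\end{equation}

Next we move $\nu$ to $Y$, smoothing it at the scale $\zeta$. Define a bounded function on $Y$ by
\[
\nu'(y)=\int_Xe^{-\zeta(x)^2/r^2}\,p^Y_{\zeta(x)^2}(y_x,y)\,d\nu(x).
\]
If $u$ is a $C$-Lipschitz function on $Y$ with $|u|\le Cr$, then \eqref{eq:lip} and $1-e^{-a^2}\le a$ give
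\begin{equation}\label{eq:move}
\Bigl|\int u\nu'\,d\m_Y-\int u(y_x)\,d\nu(x)\Bigr|\le CJ.
\end{equation}
Apply \eqref{eq:var} on $Y$ to the function $\phi+\nu'$, with test function $\tilde v$. Since $\int\phi v\,d\m_X+\int v\,d\nu=\E^X_r(v)$, the bounds \eqref{eq:energy}, \eqref{eq:move}, and Lemma~\ref{lem:HL}(i) yield
\begin{equation}\label{eq:main}
\int(\phi+\nu')R_r^Y(\phi+\nu')\,d\m_Y\ge\E_r^X(v)-\frac{CI}{\tau r}-CJ.
\end{equation}
Put $F'=R_r^Y\phi$, and expand both sides of \eqref{eq:main} using $v=F+w$. This gives
\begin{equation}\label{eq:expand}
\D_r(\phi,\phi)\ge-\frac{CI}{\tau r}-CJ-2A_1-A_2,
\end{equation}
where
\[
A_1=\int F'\nu'\,d\m_Y-\int F\,d\nu,\qquad A_2=\int\nu'R_r^Y\nu'\,d\m_Y-\E_r^X(w).
\]

By \eqref{eq:Omega},
\[
|F'(y_x)-F(x)|\le\int_0^\infty e^{-t/r^2}\,\Omega\zeta(x)\,r^{-2}\,dt=\Omega\zeta(x).
\]
With \eqref{eq:move}, this gives $|A_1|\le C\Omega J$.

To estimate $A_2$, put $t_0(x,x')=\zeta(x)^2+\zeta(x')^2$. The semigroup property gives
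\[
\int\nu'R^Y_r\nu'\,d\m_Y=\iint\int_{t_0}^\infty e^{-t/r^2}p_t^Y(y_x,y_{x'})\,dt\,d\nu(x)\,d\nu(x'),
\]
and the eigenfunction expansion of $w$ gives
\[
\E^X_r(w)=\int_0^\infty e^{-t/r^2}\iint p_t^X(x,x')\,d\nu(x)\,d\nu(x')\,dt.
\]
By \eqref{eq:gauss} and \eqref{eq:frost}, $\int p_t^X(x,\cdot)\,d|\nu|\le C/\min\{\sqrt t,r\}$. In particular, the last integral converges absolutely. By symmetry in $x$ and $x'$, its part with $t<t_0$ is at most
\[
2\int_X\int_0^{2\zeta(x)^2}\frac{Ce^{-t/r^2}}{\min\{\sqrt t,r\}}\,dt\,d|\nu|(x)\le CJ.
\]
For $t\ge t_0$ we use Lemma~\ref{lem:kernel}, and then \eqref{eq:schur} with $M=C/\min\{\sqrt t,r\}$. We conclude that
\[
|A_2|\le CJ+CL^{N/2}\Omega J\int_{\delta^2}^\infty\frac{e^{-t/r^2}}{\min\{t,r^2\}}\,dt\le CL^{N/2+1}\Omega J.
\]
Substituting these bounds and \eqref{eq:trace} into \eqref{eq:expand} completes the proof.
\end{proof}

\section{Duhamel's formula: Bounds for the heat flows in terms of the resolvents}\label{sec:Duh}

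We first put Proposition~\ref{prop:res} in a form where one of the two functions is an arbitrary Lipschitz function.

\begin{lemma}\label{lem:local}
Let $r\in[4\delta,1]$ and $z\in X$. Let $\psi\colon X\to[-1,1]$ be $r^{-1}$-Lipschitz and vanish outside $B(z,r)$. Then, for every Lipschitz $b\colon Z\to\mathbb R$,
\[
\Bigl|\int_X\psi(x)\bigl(R_r^Xb(x)-R_r^Yb(y_x)\bigr)\,d\m_X\Bigr|\le CL^{N+1}\Theta\,r^2\Lip b\int_{B(z,r)}\zeta\,d\m.
\]
\end{lemma}

\begin{proof}
Adding a constant to $b$ does not change the left side, so we may assume $b(z)=0$ and $\Lip b=1$. Extend $\psi$ to a $2r^{-1}$-Lipschitz function $Z\to[-1,1]$ that vanishes outside $B(z,2r)$.

Let $\Lambda=C_0L+4$ and $E=B(z,2\Lambda r)$. Let $\chi\colon Z\to[0,1]$ be $(\Lambda r)^{-1}$-Lipschitz, equal to $1$ on $B(z,\Lambda r)$, and zero outside $E$. By \eqref{eq:offdiag}, both resolvents of $(1-\chi)b$ are $O(r^2\delta)$ on $B(z,2r)$. Since $\zeta\ge\delta$, we may replace $b$ with $\hat b=\chi b$.

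We have $|\hat b|\le2\Lambda r$ and $\Lip\hat b\le3$. By \eqref{eq:transfer},
\[
\Bigl|\int_X\psi(x)R^Y_r\hat b(y_x)\,d\m_X-\int_Y\psi R_r^Y\hat b\,d\m_Y\Bigr|\le C\Lambda r^2I.
\]
The functions $\psi/(2r)$ and $\hat b/(3\Lambda r^2)$ are admissible, and so are half their sum and half their difference. Polarization and Proposition~\ref{prop:res} give
\[
|\D_r(\hat b,\psi)|\le C\Lambda\Theta r^2I.
\]
Finally, Lemma~\ref{lem:weight}(i) on the balls $B(z,2\Lambda r+2^jr)$, $j\ge0$, gives
\[
I\le C\Lambda^NV(z,r)\inf_{B(z,r)}\zeta\le C\Lambda^N\int_{B(z,r)}\zeta\,d\m.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:heat}
For every $\tau\in(0,1)$, we have $\Omega\le CL^{N+2}\Theta$.
\end{proposition}

\begin{proof}
Fix $T>0$, a $1$-Lipschitz function $f$ on $Z$, and a pair $(x_0,y_0)$ representing $z$. Write $\zeta_0=\zeta(z)$. If $T\le2\zeta_0^2$, then $|P_T^Xf(x_0)-P^Y_Tf(y_0)|\le C\zeta_0$ by \eqref{eq:lip}. Otherwise define
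\[
\Phi(t)=\int_Xp_t^X(x_0,x)\,P^Y_{T-t}f(y_x)\,d\m_X(x),\qquad\zeta_0^2\le t\le T-\zeta_0^2.
\]
By \eqref{eq:lip},
\begin{equation}\label{eq:ends}
|\Phi(\zeta_0^2)-P_T^Yf(y_0)|+|\Phi(T-\zeta_0^2)-P_T^Xf(x_0)|\le C\zeta_0.
\end{equation}

Fix $t$ and put $r^2=\min\{t,T-t,1\}$, so that $4\delta\le r\le1$. Set
\[
u=p_t^X(x_0,\cdot),\qquad v=P_{T-t}^Yf,\qquad\alpha=(r^{-2}-\Delta)u,\qquad b=(r^{-2}-\Delta)v.
\]
By \eqref{eq:lip}, $\Lip b\le Cr^{-2}e^{-c(T-t)}$. Extend $b$ to $Z$. Since $u=R_r^X\alpha$, $v=R_r^Yb$, and $\int u\,d\m_X=1$,
\begin{align*}
\Phi'(t)&=\int_X\bigl(u(x)b(y_x)-\alpha(x)v(y_x)\bigr)\,d\m_X\\
&=\int_X\alpha(x)\bigl(R_r^Xb(x)-R_r^Yb(y_x)\bigr)\,d\m_X+O(\delta\Lip b).
\end{align*}

Take a partition of unity $\{\chi_j\}$ on $X$ by $Cr^{-1}$-Lipschitz functions, subordinate to balls $B(z_j,r)$ with $z_j\in X$ and bounded overlap. Since $t\ge r^2$ and $t\ge\zeta_0^2$, the bound \eqref{eq:gauss} and Lemma~\ref{lem:weight}(ii) give
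\[
\|\chi_j\alpha\|_\infty+r\Lip(\chi_j\alpha)\le\frac{C\,e^{-d(z,z_j)^2/(Ct)}}{r^2\,V(z,\sqrt t)}.
\]
Apply Lemma~\ref{lem:local} to each $\chi_j\alpha$ and sum. By Lemma~\ref{lem:weight}(i), we obtain
\begin{align*}
|\Phi'(t)|&\le C\Lip b\,\Bigl(\delta+L^{N+1}\Theta\int_Z\frac{e^{-d(z,z')^2/(Ct)}}{V(z,\sqrt t)}\,\zeta(z')\,d\m(z')\Bigr)\\
&\le CL^{N+1}\Theta\,\zeta_0\,\frac{e^{-c(T-t)}}{\min\{t,T-t,1\}}.
\end{align*}
The last fraction has integral at most $CL$ over $[\zeta_0^2,T-\zeta_0^2]$. Together with \eqref{eq:ends}, this proves the proposition.
\end{proof}

We can now eliminate $\Omega$ from the right side.

\begin{theorem}[Pointwise stability of the heat flow]\label{thm:Omega}
For all $(\delta,\theta)$-close $X,Y\in\M$ and all $0<\epsilon\le1/2$, the inequality \eqref{eq:Omega} holds with
\[
\Omega\le CL^{N+2}\bigl(C\epsilon^{-1}L^{3N/2+3}\bigr)^{1/\epsilon}.
\]
\end{theorem}

\begin{proof}
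Proposition~\ref{prop:heat} states that, for some $C\ge1$,
\[
\Omega\le CL^{N+2}\tau^{-1}+C\epsilon^{-1}\tau^\epsilon L^{3N/2+3}\,\Omega.
\]
Choose $\tau$ so that the coefficient of $\Omega$ on the right is $1/2$. Since $\Omega$ is finite, the bound follows.
\end{proof}

\section{Estimates for the eigenvalues and eigenfunctions on $\RCD$ spaces and from data sets}\label{sec:final}

To compare the spectra, we regard $L^2(\m_X)$ and $L^2(\m_Y)$ as subspaces of $L^2(\pi)$. Let $\mathsf P_t^X$ and $\mathsf P_t^Y$ be the integral operators on $L^2(\pi)$ with kernels $p_t^X(x,x')$ and $p_t^Y(y,y')$. They are compact and nonnegative, and their nonzero eigenvalues are $e^{-t\lambda_k(X)}$ and $e^{-t\lambda_k(Y)}$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:GHP}]
Take $\epsilon=\sqrt{(\log L)/L}$, which is at most $1/2$. Then $\Omega\delta^{-\epsilon}\le\exp(C\sqrt{L\log L})$ by Theorem~\ref{thm:Omega}.

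If $d(x,y)\le\delta$ and $d(x',y')\le\delta$, then
\begin{equation}\label{eq:time1}
|p_1^X(x,x')-p_1^Y(y,y')|\le CL^{N/2}\Omega\,\bigl(\zeta(x)+\zeta(x')\bigr).
\end{equation}
This is Lemma~\ref{lem:kernel} if $\zeta(x),\zeta(x')\le1$, and otherwise it follows from $p_1\le C$. The remaining pairs have $\pi\otimes\pi$-measure at most $2\delta$. By Lemma~\ref{lem:weight}(iv),
\begin{equation}\label{eq:L1}
\xi:=\iint|p_1^X(x,x')-p_1^Y(y,y')|\,d\pi\,d\pi\le\delta\exp\bigl(C\sqrt{L\log L}\bigr).
\end{equation}

Let $\phi$ be a unit vector in the span of the first $k+1$ eigenfunctions of $X$. Since $p_1\le C$ and $\lambda_k(X)\le C_k$, we have $\|\phi\|_\infty\le C_k$. Hence
\[
\langle\phi,\mathsf P_1^Y\phi\rangle\ge\langle\phi,\mathsf P_1^X\phi\rangle-C_k\xi\ge e^{-\lambda_k(X)}-C_k\xi.
\]
The max--min principle gives $e^{-\lambda_k(Y)}\ge e^{-\lambda_k(X)}-C_k\xi$. Exchanging $X$ and $Y$, and using $\lambda_k\le C_k$ once more, we obtain the theorem.
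\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infty}]
Take $\epsilon=1/2$. Then $\zeta=C_1\delta$, and $\Omega\le CL^{4N+8}$ by Theorem~\ref{thm:Omega}. The bound for $W_1$ follows from \eqref{eq:Omega} by Kantorovich duality.

Lemma~\ref{lem:kernel}, \eqref{eq:schur}, and Schur's test give
\[
\|\mathsf P_t^X-\mathsf P_t^Y\|\le CL^{N/2}\Omega\,\delta\,\bar t^{-1/2}\qquad(t\ge C_1^2\delta^2).
\]
For smaller $t$, this norm is at most $2$. The compact operator
\[
\mathsf A^X=\frac1{\Gamma(1/2)}\int_0^\infty t^{-1/2}e^{-t}\,\mathsf P_t^X\,dt
\]
has the nonzero eigenvalues $(1+\lambda_k(X))^{-1/2}$, and the same holds for $Y$. Integrating in $t$ gives
\[
\|\mathsf A^X-\mathsf A^Y\|\le CL^{N/2+1}\Omega\,\delta\le C\delta L^{5N+9}.
\]
Weyl's inequality for the eigenvalues completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EF}]
Let $p=1$ if $\theta=\delta$, and let $p=\infty$ if $\theta=0$. Write $\mathsf P=\mathsf P_1^Y$ and $\mu=e^{-\lambda_k(X)}$. Let $\Pi$ be the orthogonal projection of $L^2(\pi)$ onto the span of the eigenfunctions of $Y$ specified in the theorem. The kernels of $\mathsf P$ and $\Pi$ are bounded by $C_k$.

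Set $g=\Pi f$ and $h=f-g$. Then
\[
(\mu-\mathsf P)h=e,\qquad\text{where }e=(1-\Pi)(\mathsf P_1^X-\mathsf P)f.
\]
We have $\|f\|_\infty\le C_k$. Hence \eqref{eq:L1} gives $\|e\|_1\le C_k\delta\exp(C\sqrt{L\log L})$ when $\theta=\delta$, and \eqref{eq:time1} gives $\|e\|_\infty\le C_k\delta L^{5N+9}$ when $\theta=0$.

On the range of $1-\Pi$, the inverse of $\mu-\mathsf P$ has $L^2$ norm at most $C_k/\gamma$. Moreover,
\[
h=\mu^{-1}e+\mu^{-2}\mathsf Pe+\mu^{-2}\mathsf P(\mu-\mathsf P)^{-1}\mathsf Pe.
\]
Since $\mathsf P$ maps $L^1$ boundedly into $L^\infty$, we get $\|h\|_p\le C_k\gamma^{-1}\|e\|_p$. When $p=\infty$, this bounds $|f(x)-g(y)|$ on the support of $\pi$. The bound extends to all pairs with $d(x,y)\le\delta$, because this support projects onto $X$ and $g$ is $C_k$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
Put $h=\eta+Cn^{-1/N}\log^2n$, with $C$ so large that $h\ge2/n$ and Lemma~\ref{lem:sample} applies. With probability at least $1-n^{-q}$,
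\[
W_\infty\Bigl(\tfrac1n\textstyle\sum_i\delta_{x_i},\m_X\Bigr)\le h-\eta,
\]
and then $\operatorname{mis}(X)\le h$. Hence there are points $y_i\in\hat X$ for which the expression defining the misfit is at most $2h$. In particular, $|d(x_i,x_j)-d(y_i,y_j)|\le3h$. Therefore
\[
d(x,y)=\min_i\{d(x,x_i)+2h+d(y_i,y)\}\qquad(x\in X,\ y\in\hat X)
\]
defines a metric on the disjoint union of $X$ and $\hat X$. In this metric $W_\infty(\m_X,\m_{\hat X})\le5h$. Both measures have full support, so the two spaces are $(5h,0)$-close. If $5h\le e^{-10}$, apply Theorem~\ref{thm:infty} and use $\log(1/(5h))\le\log n$. Otherwise the assertion is trivial, since its left side is at most $1$.
\end{proof}

\appendix
\section{$W_\infty$ bounds for data sets}\label{app}

This appendix proves the two transport estimates used above. We write $A^h$ for the closed $h$-neighborhood of a set $A$. By Strassen's theorem \cite{Str}, $W_\infty(\mu,\mu')\le h$ if $\mu(A)\le\mu'(A^h)$ for all closed $A$.

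\begin{lemma}\label{lem:upgrade}
Let $X\in\M$ be embedded in a compact metric space, and let $\mu$ be a probability measure supported in $X^h$. If $\theta>0$ and $\mu(A)\le\m_X(A^h)+\theta$ for all closed $A$, then $W_\infty(\mu,\m_X)\le h+C\theta^{1/N}$.
\end{lemma}

\begin{proof}
We may assume $\theta\le1$. By \eqref{eq:doub}, all balls of $X$ of radius $a=C\theta^{1/N}$ have measure at least $\theta$. Let $A$ be a nonempty closed subset of the support of $\mu$, so that $A^h$ meets $X$. Since $X$ is connected, either $X\subset A^{h+3a}$, or some $x\in X$ has $d(x,A)=h+2a$. In the second case, $B(x,a)\subset A^{h+3a}\setminus A^h$. In both cases $\mu(A)\le\m_X(A^{h+3a})$.
\end{proof}

The next bound is of a type well known in the theory of random matching. The use of the heat flow follows Ambrosio--Stra--Trevisan \cite{AST}.

\begin{lemma}\label{lem:sample}
Let $X\in\M$, and let $\mu_n$ be the empirical measure of $n\ge2$ independent points with law $\m_X$. With probability at least $1-n^{-q}$,
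\[
W_\infty(\mu_n,\m_X)\le C(K,N,D,q)\,n^{-1/N}\log^2n.
\]
\end{lemma}

\begin{proof}
Let $r=(C_3n^{-1}\log n)^{1/N}$, where $C_3$ is large in terms of $K,N,D,q$. We may assume $r\le1/2$. Put $u_t=\frac1n\sum_ip_t(x_i,\cdot)$.

For $r^2\le t\le1$, both the supremum and the variance of each $p_t(x_i,x)$ are at most $Ct^{-N/2}$, and $\Lip u_t\le Cn^{3/2}$. Apply Bernstein's inequality at dyadic times and on a net of mesh $cn^{-3}$, which has at most $Cn^{3N}$ points. The maximum principle covers the intermediate times. We find that, with probability at least $1-n^{-q}$,
\[
\|u_t-1\|_\infty\le\frac12\Bigl(\frac{r^2}t\Bigr)^{N/4}\le\frac r{2\sqrt t}\qquad(r^2\le t\le1).
\]
On this event, $u_t\ge1/2$ and $\Lip u_t\le C're^{-ct}/\bar t$ for all $t\ge2r^2$. Put
\[
h(t)=2C'r\int_{2r^2}^te^{-cs}\,\frac{ds}{\bar s},
\]
so that $h(t)\le Cr\log n$.

Let $A$ be closed, and let $\vartheta$ be a smooth nonincreasing function with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[r,\infty)$. Then
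\[
\frac d{dt}\int\vartheta\bigl(d(\cdot,A)-h(t)\bigr)u_t\,d\m_X=\int|\vartheta'|\bigl(h'u_t+\langle\nabla d(\cdot,A),\nabla u_t\rangle\bigr)\,d\m_X\ge0.
\]
Letting $t\to\infty$ gives $\int_Au_{2r^2}\,d\m_X\le\m_X(A^{Cr\log n})$. The Gaussian bound \eqref{eq:gauss} gives
\[
\mu_n(A)\le\int_{A^{Cr\log n}}u_{2r^2}\,d\m_X+r^N.
\]
Thus $\mu_n(A)\le\m_X(A^{2Cr\log n})+r^N$ for all closed $A$, and Lemma~\ref{lem:upgrade} completes the proof.
\end{proof}

\end{document}
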